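# Airy universality at the edge of interacting one-dimensional quantum gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edge of the ground state of an interacting one-dimensional gas in a trap is described by the Airy line ensemble. In particular, the last particle has GUE Tracy–Widom fluctuations. On the lattice this holds for every finite-range interaction satisfying a stability bound, which includes all repulsive interactions and the XXZ chain for all $\Delta>-1$. For $N$ Lieb–Liniger bosons with coupling $c\ge1$ in a harmonic trap, it holds exactly when $c\gg N^{1/8}$. We use neither integrability nor smallness of the interaction.

## 1. Introduction

### 1.1 The problem and previous results

The rightmost of many trapped free fermions has Tracy–Widom fluctuations, and its imaginary-time trajectory converges to the Airy$_2$ process. Two predictions say that this survives interactions.

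* Ferrari, Prähofer and Spohn [FPS] analysed the terrace-ledge-kink (TLK) model of a crystal facet, whose ledges are world lines of free fermions. They predicted that its scaling law for the border ledge is universal among short-range models.
* Stéphan [St] predicted Tracy–Widom fluctuations, with explicit scales, for the trapped Lieb–Liniger gas and for the XXZ chain in a slowly varying field. His evidence is numerical and heuristic.

The best previous results we know for trapped short-range gases concern free fermions. Deleporte and Lambert [DL] proved edge universality for general smooth traps. Ferrari and Shlosman [FS] proved convergence to the Airy$_2$ process for a linear potential with a wall. Dimitrov and Serio [DS] extended this to the whole line ensemble.

Airy limits are also known for some other models that are not free-fermionic. These include ASEP and the stochastic six-vertex model [ACH], and alternating sign matrices [Li]. Those proofs combine exact solvability with the characterization theorem of [AH]. Two further preprints on edge fluctuations are [X1, X2]. We have seen only excerpts of them; [X1] concerns the domain-wall six-vertex model, and [X2] appears to concern fronts out of equilibrium. We know of no earlier proof of Stéphan's predictions away from the free points.

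We start from the idea of [FS], which has its roots in [PS]: obtain the Airy process without contour integrals, as the filled Fermi sea of the Airy operator
$$h=-\frac{d^2}{du^2}+u .$$
With interactions there is no determinantal kernel to analyse. We show that the Fermi sea is nevertheless forced, because adding or removing a particle cannot lower the energy of a ground state.

### 1.2 Results

A *system* is a particle-conserving Hamiltonian $\mathcal H$ with a normalized ground state $\psi$. The energy $E$ of $\psi$ is minimal over all particle numbers, and $\psi$ has a definite particle number. Uniqueness is not assumed. Put $K=\mathcal H-E\ge0$.

We write $u_1>u_2>\cdots$ for the rescaled positions and $N(s)=\#\{j:u_j>s\}$. We consider sequences of systems, usually omitting the index $n$. Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble.

**Definition.** A sequence of systems has an *Airy edge* if, for all $t_1\le\dots\le t_m$, all $s_i\in\mathbb R$ and all bounded $F_i$,
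$$\big\langle\psi,F_1(N(s_1))e^{-(t_2-t_1)K}F_2(N(s_2))\cdots F_m(N(s_m))\psi\big\rangle\to\mathbb E\prod_{i=1}^mF_i\big(\#\{j:\mathcal A_j(t_i)>s_i\}\big),\tag{1}$$
and if (1) also holds for $m=1$, $F_1(k)=k$.

In particular, under $|\psi|^2$ the position $u_1$ then converges to the GUE Tracy–Widom law.

Potentials $v_n$, defined on intervals or lattice intervals that exhaust $\mathbb R$, are *admissible* if:

* **(V1)** $v_n(u)-u\to0$ locally uniformly;
* **(V2)** $\lim_{L\to\infty}\liminf_n\inf_{u\ge L}v_n(u)=\infty$;
* **(V3)** $v_n(u)\ge-C(1+|u|)^\nu$ for some fixed $C,\nu$.

**Lattice gases.** Let $\Lambda\subset\mathbb Z$ be a finite interval. The Hilbert space has an orthonormal basis of configurations $S=\{x_1>x_2>\cdots\}\subset\Lambda$. Let $a_x$ be the Jordan–Wigner fermions, with $a_x=0$ outside $\Lambda$, and let $n_x=a_x^*a_x$. Fix a range $R\ge1$, and call an interval $B\subset\Lambda$ of $R+1$ sites a *block*. Set
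$$H=T+W+\sum_xV(x)n_x,\qquad T=\sum_{x\in\mathbb Z}(a_{x+1}-a_x)^*(a_{x+1}-a_x),\qquad W=\sum_BW_B.$$
Each $W_B$ is Hermitian, acts only on the occupation variables in $B$, conserves their sum $N_B$, and vanishes when $N_B\le1$. We assume, uniformly along the sequence,
$$\|W_B\|\le C,\qquad T+W\ge\beta T\quad\text{for some }\beta>0.\tag{2}$$
The second condition holds for every $W\ge0$. Translation invariance is not required.

**Theorem 1.** Let $\ell\to\infty$. Assume (2), and assume that $v(u)=\ell^2V(\ell u)$ is admissible.

(a) With $\mathcal H=\ell^2H$ and $u_j=x_j/\ell$, the systems have an Airy edge.

(b) Suppose also that the off-diagonal entries of $H$ are nonpositive, and take $\psi\ge0$. Let $S_t$ be the stationary Markov chain with law $\psi^2$ and rates $-\mathcal H(S,S')\psi(S')/\psi(S)$. Then $(u_j(S_t))_{j\ge1}$ converges in law to $(\mathcal A_j(t))_{j\ge1}$, uniformly on compact sets. Moreover,
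$$\operatorname{Var}\big(u_1(S_t)-u_1(S_0)\big)\to\operatorname{Var}\big(\mathcal A_1(t)-\mathcal A_1(0)\big).\tag{3}$$

For $V(x)=x/\lambda$ and $\ell=\lambda^{1/3}$, (3) is the scaling law of [FPS]. It therefore holds for TLK models with any finite-range ledge interaction satisfying (2). We make no claim about solid-on-solid or Ising facets.

**The XXZ chain.** For $\Delta>-1$ consider
$$\sum_x\Big(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\Delta S^3_xS^3_{x+1}-m(\varepsilon x)S^3_x\Big)$$
on $[-A,A]$, with frozen boundary spins, as $\varepsilon\to0$ and $\varepsilon A\to\infty$. Let $m$ be increasing and polynomially bounded, with $m(+\infty)=\infty$, $m(y_*)=1+\Delta$ and $m'(y_*)>0$.

Regard down spins as particles and rotate every other spin by $\pi$ about the third axis. Up to a constant and bounded fields at the two end sites, twice the Hamiltonian becomes
$$T+2\Delta\sum_xn_xn_{x+1}+2\sum_x\big(m(\varepsilon x)-1-\Delta\big)n_x.$$
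Since $2n_xn_{x+1}\le(a_{x+1}-a_x)^*(a_{x+1}-a_x)$, condition (2) holds with $\beta=\min(1,1+\Delta)$. After centring at $\lfloor y_*/\varepsilon\rfloor$, the potential is admissible with $\ell=(2\varepsilon m'(y_*))^{-1/3}$. Theorem 1 thus proves Stéphan's prediction, with his scale, for all $\Delta>-1$.

**Lieb–Liniger gases.**

**Theorem 2.** Consider bosons on an interval $\Lambda\subset\mathbb R$, with Dirichlet conditions and
$$\mathcal H=\sum_i\big(-\partial_i^2+v(u_i)\big)+2\gamma\sum_{i<j}\delta(u_i-u_j),\qquad\gamma\in[1,\infty].$$
Suppose the potentials are admissible, each is continuous and bounded below, and ground states exist. If $\gamma\to\infty$, the systems have an Airy edge.

Here $\gamma$ is measured in edge units, so $\gamma\to\infty$ does not make the bulk free-fermionic. To see this, let $E_N$ be the ground-state energy of
$$H_N=\sum_{i=1}^N(-\partial_i^2+x_i^2)+2c\sum_{i<j}\delta(x_i-x_j).$$
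Put $\mu=E_N-E_{N-1}$, with both energies at the same $c$, and $\ell=(4\mu)^{-1/6}$.

**Theorem 3.** Let $c=c_N\ge1$. With $u_j=(x_j-\sqrt\mu)/\ell$ and $K=\ell^2(H_N-E_N)$, the ground states of $H_N$ have an Airy edge if and only if $c_N/N^{1/8}\to\infty$.

Stéphan's regime of fixed bulk interaction strength is $c\asymp N^{1/2}$.

Below, $C$ and $\kappa$ denote positive constants independent of $n$, and estimates are meant for large $n$. We write $d\Gamma$ for second quantization.

## 2. A criterion for an Airy edge

Functions of ordered configurations form the fermionic Fock space over $\mathfrak h=\ell^2(\Lambda)$ or $L^2(\Lambda)$. For bosons this is Girardeau's identification.

Define a contraction $\iota:L^2(\mathbb R)\to\mathfrak h$ by restriction in the continuum, and by $(\iota f)(x)=\ell^{1/2}\int_{x/\ell}^{(x+1)/\ell}f$ on the lattice. Write $a(f)$ for $a(\iota f)$, and $a^\sharp$ for either $a$ or $a^*$. Then
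$$\|a^\sharp(f)\|\le\|f\|,\qquad\{a(f),a^*(g)\}=\langle\iota f,\iota g\rangle\to\langle f,g\rangle.$$
Let $q$ be the quadratic form of $K$ and $\mathcal D$ the finite-particle vectors in its domain. Put $\|\varphi\|_+^2=\|\varphi\|^2+q(\varphi,\varphi)$.

For $r\in\mathbb N$, divide $(s,s+r]$ into $r^2$ intervals $J$ of length $1/r$. Let $e_J\in\mathfrak h$ be the normalized indicator of $\{u\in J\}$, and set
$$N^r(s)=\sum_Ja^*(e_J)a(e_J).$$
The operator $N(s)-N^r(s)$ is the second quantization of a projection. It has nonnegative integer spectrum and commutes with $N^r(s)$.

**Proposition 4.** The following two conditions imply an Airy edge.

**(C1)** For $f\in C_c^\infty(\mathbb R)$, the operators $a^\sharp(f)$ preserve $\mathcal D$, and uniformly in $\varphi,\xi\in\mathcal D$,
$$q(a^*(f)\varphi,\xi)-q(\varphi,a(f)\xi)=\langle a^*(hf)\varphi,\xi\rangle+o(1)\|\varphi\|_+\|\xi\|_+.$$

**(C2)** For each $s$ there are $\eta_r\to0$ such that $N(s)-N^r(s)\le\eta_r(K+1)$ for $n\ge n_0(r)$.

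*Proof.* We use the classical facts that $h$ is essentially self-adjoint on $C_c^\infty$ and has no eigenvalues. Let $\Pi_\pm$ be its spectral projections onto the positive and negative half-lines.

**Step 1: approximate dynamics.** Let $a=a(f)$ with $f\in C_c^\infty$. Apply (C1) to the pairs $(a\varphi,\varphi)$ and $(\varphi,a^*\varphi)$, take real parts, and use the anticommutation relation. This gives
$$q(a\varphi,a\varphi)+q(a^*\varphi,a^*\varphi)\le\|f\|^2q(\varphi,\varphi)+C\big(\|a\varphi\|_++\|a^*\varphi\|_+\big)\|\varphi\|_+.$$
Hence $\|a^\sharp(f)\varphi\|_+\le C_f\|\varphi\|_+$.

Let $\mathcal P$ be the set of formal polynomials in the $a^\sharp(f)$, $f\in C_c^\infty$. Let $D$ be the derivation with $Da^*(f)=a^*(hf)$ and $Da(f)=-a(hf)$. For $P\in\mathcal P$, the norm $\|P\psi\|_+$ is bounded. Starting from $q(\psi,\cdot)=0$, induction on the degree with (C1) and its complex conjugate gives
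$$q(P\psi,\xi)=\langle(DP)\psi,\xi\rangle+o(1)\|\xi\|_+.$$
For $z\notin[0,\infty)$, insert $\xi=(K-\bar z)^{-1}\xi'$, which satisfies $\|\xi\|_+\le C_z\|\xi'\|$. We obtain
$$\big\|P\psi-(K-z)^{-1}(DP-zP)\psi\big\|\to0.\tag{4}$$

**Step 2: positivity fills the Fermi sea.** Let $U_nf=a^*(f)\psi_n$. Consider the functions $F\in C_0(\mathbb R)$ for which
$$\|F(K_n)U_nf-U_nF(h)f\|\to0\quad\text{for every }f\in L^2(\mathbb R).$$
They form a closed subalgebra. It contains $(x\pm i)^{-1}$, by (4) and the density of $(h\pm i)C_c^\infty$. By Stone–Weierstrass it is all of $C_0(\mathbb R)$.

Choose $F$ positive on $(-\infty,0)$ and zero on $[0,\infty)$. Then $F(K_n)=0$, while $F(h)$ has dense range in $\operatorname{Ran}\Pi_-$. The same argument applies to $f\mapsto a(\bar f)\psi$, with $-h$ in place of $h$. Therefore
$$\|a^*(\Pi_-f)\psi\|\to0,\qquad\|a(\Pi_+f)\psi\|\to0\qquad(f\in L^2(\mathbb R)).\tag{5}$$

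**Step 3: the semigroup.** Let $\mathcal F$ be the fermionic Fock space over $L^2(\mathbb R)$, with vacuum $\Omega$ and annihilators $d(f)$. Represent $\mathcal P$ on $\mathcal F$ by
$$a_\infty(f)=d(\Pi_+f)+d^*(\Pi_-\bar f),\qquad\text{and put}\quad K_\infty=d\Gamma(|h|).$$
Conjugation by $e^{itK_\infty}$ sends $a_\infty^\sharp(f)$ to $a_\infty^\sharp(e^{ith}f)$. Thus $K_\infty P\Omega=(DP)\Omega$.

Polynomials with test functions in the domain of $h$, applied to $\Omega$, form a dense $e^{itK_\infty}$-invariant subspace of the domain of $K_\infty$. This subspace is therefore a core. Since $C_c^\infty$ is a core for $h$, $\mathcal P\Omega$ is also a core for $K_\infty$.

In any monomial, split each test function using $\Pi_\pm$. Anticommute the operators in (5) to the right and their adjoints to the left. This yields
$$\langle\psi,P\psi\rangle\to\langle\Omega,P\Omega\rangle\qquad(P\in\mathcal P).\tag{6}$$

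We use convergence across Hilbert spaces as in [KS]. Write $\varphi_n\to\varphi\in\mathcal F$ if for every $\epsilon>0$ some $P\in\mathcal P$ satisfies
$$\|\varphi-P\Omega\|<\epsilon,\qquad\limsup_n\|\varphi_n-P\psi_n\|<\epsilon.$$
By (6), inner products of convergent sequences converge.

For uniformly bounded operators, write $A_n\to A$ if $\varphi_n\to\varphi$ implies $A_n\varphi_n\to A\varphi$. It suffices to check this on one sequence for each $\varphi$ in a dense set. This convergence is preserved by sums, products and norm approximations that are uniform for large $n$.

Clearly $a^\sharp(f)\to a_\infty^\sharp(f)$ for $f\in C_c^\infty$, and hence for $f\in L^2$. By (4) and the core property, $(K+1)^{-1}\to(K_\infty+1)^{-1}$. Polynomial approximation then gives $e^{-tK}\to e^{-tK_\infty}$ for $t\ge0$.

**Step 4: particle counts.** Let $F$ be bounded. The operator $F(N^r(s))$ is a fixed polynomial in the $a^\sharp(e_J)$, and $\|e_J-\iota(r^{1/2}1_J)\|\to0$. So $F(N^r(s))$ converges to an operator $F^r$ that does not depend on the systems.

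By (C2),
$$|F(N(s))-F(N^r(s))|^2\le4\|F\|_\infty^2\,\eta_r(K+1).$$
Apply this to $P\psi$. It shows that $F^rP\Omega$ is Cauchy in $r$, and that $F(N(s))$ converges to the strong limit of the $F^r$.

Consequently the left side of (1) converges, and **its limit is the same for all sequences satisfying (C1) and (C2)**. Also $\langle\psi,(N(s)-r^2)_+\psi\rangle\le\eta_r$ for large $n$. This uniform integrability extends the convergence to $F_1(k)=k$.

**Step 5: identification.** In Theorem 2 take $\gamma=\infty$, $v(u)=u$ and $\Lambda=(-\mu_n,\infty)$, with $\mu_n=(3\pi n/2)^{2/3}$. Section 4 verifies (C1) and (C2) for these systems.

The one-particle energies are $\omega_k-\mu_n$, where $-\omega_k$ are the zeros of $\mathrm{Ai}$ and $\omega_k=(\tfrac{3\pi}2(k-\tfrac14))^{2/3}(1+O(k^{-2}))$. For large $n$, exactly $n$ of them are negative. So the left side of (1) is a correlation function of $\mathcal X^n(2t)-\mu_n$, where $\mathcal X^n$ is the $n$-line Dyson Ferrari–Spohn diffusion of [FS]. By [DS, Theorem 1], this process converges in law to the Airy line ensemble, uniformly on compact sets. The common limit is therefore the right side of (1). ∎

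## 3. Lattice gases

Let $\tau_B=\sum_{x,x+1\in B}(a_{x+1}-a_x)^*(a_{x+1}-a_x)$. This is the second quantization of the Neumann Laplacian on $B$, whose kernel consists of the constants. At most one fermion can occupy the constant mode. Hence
$$1_{\{N_B\ge2\}}\le C\tau_B,\qquad|\langle W_B\varphi,\xi\rangle|\le C\|\tau_B^{1/2}\varphi\|\,\|\tau_B^{1/2}\xi\|,\qquad[\tau_B,a^\sharp(1_B)]=0.\tag{7}$$

Let $g_k(S)$ be the indicator that $x_k$ and $x_{k+1}$ exist and $x_k-x_{k+1}\le R$. By (7),
$$G:=\sum_kg_k\le CT.\tag{8}$$

For $L>0$, let $T_L$ be the part of $\ell^2T$ with $x\ge-L\ell$. Put $N_L=\#\{j:u_j\ge-L\}$ and $V_L=\sum_{u_j\ge-L}v_+(u_j)$.

### 3.1 The local energy bound

The bulk has a very large energy, about which we know nothing precise. The next lemma controls the edge regardless.

**Lemma 5.** For every $L>0$, $\;T_L+N_L+V_L\le C_L(K+1)$.

*Proof.* Put $\mathcal H'=\mathcal H-\frac\beta2T_L-N_L-\frac12V_L$. We must show that $\mathcal H'\ge E-C$. We cut each configuration after a random label, in such a way that close pairs are rarely separated.

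Note that $\mathcal H'$ is a diagonal one-body potential plus a sum $\sum_BY_B$. Each $Y_B$ is Hermitian, acts in $B$, conserves $N_B$, vanishes when $N_B=0$, and has norm at most $C\ell^2$.

**The cut.** Let $\vartheta(u)=\min(1,\max(0,-u))$, and let $\alpha\in(0,\pi/4)$ be a constant to be chosen. For a configuration with $N$ particles put $u_0=+\infty$, $\theta_{N+1}=\pi/2$, and
$$\theta_j=\alpha\,\vartheta(u_j+L)+(\tfrac\pi2-\alpha)\,\vartheta\big(u_j-\min(u_{j-1},-L)+1\big),\qquad1\le j\le N.$$
For $0\le k\le N$ define
$$\chi_k=\cos\theta_1\cdots\cos\theta_k\,\sin\theta_{k+1},\qquad p_k=\prod_{j\le k}\cos^2\theta_j=\sum_{i\ge k}\chi_i^2,$$
and set $\chi_k=p_k=0$ for $k>N$. Then $\sum_k\chi_k^2=1$. For $\ell\ge R$ the definition gives three facts.

1. If $\chi_k\ne0$ and $k<N$, then $u_{k+1}<-L$.
2. If $g_k=1$, then $\theta_{k+1}\le\alpha$, so $\chi_k^2\le p_{k+1}\tan^2\alpha$.
3. Let $m=\#\{j:u_j\ge-L-1\}$. For $i\ge1$ we have $p_{m+i}\le\cos^{2i}\alpha$, and $p_{m+i}\ne0$ implies $u_{m+i}>-L-1-2i$.

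For the last assertion, note that $\theta_j=\pi/2$ whenever $u_j\le\min(u_{j-1},-L)-2$.

**Localization.** Put $\varphi_k=\chi_k\varphi$ and $\chi=(\chi_k)_k$. The discrete IMS identity reads
$$\langle\varphi,\mathcal H'\varphi\rangle-\sum_k\langle\varphi_k,\mathcal H'\varphi_k\rangle=\frac12\sum_{S,S'}\overline{\varphi(S)}\,\mathcal H'(S,S')\,\varphi(S')\,|\chi(S)-\chi(S')|^2.$$

Consider a move $S\to S'$ inside a block whose smallest particle label is $j$. Only $\theta_j,\dots,\theta_{j+R+1}$ can change, each by $O(1/\ell)$. For $i\ge j$ we have $|\partial\chi/\partial\theta_i|^2\le p_{j-1}$. Thus $|\chi(S)-\chi(S')|^2\le C\ell^{-2}p_{j-1}(S)$.

Each $j$ accounts for boundedly many moves, and $\sum_{j\ge0}p_j=\sum_k(k+1)\chi_k^2$. Using $2|\varphi(S)\varphi(S')|\le|\varphi(S)|^2+|\varphi(S')|^2$, we get
$$\langle\varphi,\mathcal H'\varphi\rangle\ge\sum_k\big\langle\varphi_k,(\mathcal H'-C(k+1))\varphi_k\big\rangle.\tag{9}$$

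**Splitting.** Let $S^k$ be the $k$ rightmost particles of $S$. On configurations with at least $k$ particles, define the isometry $U_k|S\rangle=|S^k\rangle\otimes|S\setminus S^k\rangle$.

The potential splits exactly between the two factors. The Hermitian operator $Y_B-U_k^*(Y_B\otimes1+1\otimes Y_B)U_k$ annihilates $|S\rangle$ unless both $x_k$ and $x_{k+1}$ lie in $B$. Therefore
$$\mathcal H'\ge U_k^*(\mathcal H'\otimes1+1\otimes\mathcal H')U_k-C\ell^2g_k.\tag{10}$$

By fact 1, the second factor of $U_k\varphi_k$ has no particles in $[-L,\infty)$. On such states $\mathcal H'$ has the same expectation as $\mathcal H$, which is at least $E$. By fact 2,
$$\sum_kg_k\chi_k^2\le\tan^2\alpha\sum_k\chi_k^2\,G(S^k).$$
By (8), we can fix $\alpha$ so small that the last terms of (10) together cost at most $\frac\beta4\ell^2T$ in the first factor. Now (2), (9) and (10) give
$$\langle\varphi,\mathcal H'\varphi\rangle\ge(E-C)\|\varphi\|^2+\sum_k\Big\langle U_k\varphi_k,\Big[\big(\tfrac\beta4\ell^2T+d\Gamma(w)\big)\otimes1\Big]U_k\varphi_k\Big\rangle,$$
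where $w=v-(1+\frac12v_+)1_{\{u\ge-L\}}-C$.

**The remaining potential.** By fact 3 and (V3), the part of $w$ on $\{u<-L-1\}$ contributes, for each configuration,
$$\sum_{i\ge1}p_{m+i}\,w(u_{m+i})\ge-C\sum_{i\ge1}(L+2+2i)^\nu\cos^{2i}\alpha\ge-C.$$

By (V1) and (V2), the rest of $w$ is at least $-A1_{[-A,A]}$ for some fixed $A$. Drop all bonds outside $[-A,A]$. The rescaled Neumann Laplacian on this interval has eigenvalues at least $\kappa i^2$, $i=0,1,\dots$, and each mode holds at most one fermion. So
$$\tfrac\beta4\ell^2T-A\,d\Gamma(1_{[-A,A]})\ge-\sum_{i\ge0}\big(A-\tfrac\beta4\kappa i^2\big)_+\ge-C.\qquad∎$$

### 3.2 Proof of Theorem 1(a)

Take $L>|s|$. The discrete Poincaré inequality on each interval $J$ gives
$$N(s)-N^r(s)\le Cr^{-2}T_L+\Big(\inf_{u>s+r}v\Big)^{-1}V_L$$
for large $r$. Lemma 5 and (V2) yield (C2).

For (C1), let $f\in C_c^\infty$ be supported in $(-L+1,L-1)$, and put $F=\iota f$. The commutator of $a^*(F)$ with the one-body part of $\mathcal H$ is $a^*(hf)+o(1)$ in norm, by Taylor expansion and (V1).

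Since $W_B$ conserves $N_B$, it commutes with $a_x^\sharp$ for $x\notin B$. It remains to bound
$$\ell^2\sum_B\big\langle[W_B,a^*(F1_B)]\varphi,\xi\big\rangle,$$
where the sum runs over blocks meeting the support of $F$.

Write $F1_B=b_B1_B+F_B$, with $|b_B|\le C\ell^{-1/2}$ and $\|F_B\|\le C\ell^{-3/2}$. By (7), the constant part contributes at most
$$C\ell^{-1/2}\|\tau_B^{1/2}\varphi\|\,\|\tau_B^{1/2}\xi\|.$$
The operator $[W_B,a^*(F_B)]$ raises $N_B$ by one and vanishes on $\{N_B=0\}$. By (7), it contributes at most
$$C\ell^{-3/2}\|N_B^{1/2}\varphi\|\,\|\tau_B^{1/2}\xi\|.$$

For these blocks, Lemma 5 gives $\sum_B\tau_B\le C\ell^{-2}(K+1)$ and $\sum_BN_B\le C(K+1)$. By Cauchy–Schwarz the total is at most
$$C\ell^2\big(\ell^{-1/2}\ell^{-2}+\ell^{-3/2}\ell^{-1}\big)\|\varphi\|_+\|\xi\|_+\le C\ell^{-1/2}\|\varphi\|_+\|\xi\|_+.$$
This proves (C1), and Proposition 4 applies. ∎

### 3.3 Proof of Theorem 1(b)

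The eigenvalue equation shows that $\mathcal H$ does not connect the support of $\psi$ to its complement. The chain is thus well defined and reversible, with generator $-\psi^{-1}K\psi$. So (1) gives convergence of finite-dimensional distributions. In particular, the number of particles tends to infinity.

For tightness we use the forward–backward decomposition of Lyons and Zheng [LZ]. Fix $j$ and $t_0$. Let $M$ and $\widehat M$ be the Dynkin martingales of $u_j$ for the chain and for its time reversal on $[0,t_0]$. They have the same law, and away from jump times
$$u_j(S_t)-u_j(S_0)=\tfrac12\big(M_t+\widehat M_{t_0-t}-\widehat M_{t_0}\big).\tag{11}$$

Write $S\sim S'$ if $\mathcal H(S,S')\ne0$ and $x_j(S)\ne x_j(S')$. This relation is symmetric and has bounded degree. The jumps of $M$ are at most $R/\ell$, and $\langle M\rangle_t=\int_0^t\Gamma(S_s)\,ds$ with
$$\Gamma(S)\le C\sum_{S'\sim S}\frac{\psi(S')}{\psi(S)}.$$
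Consequently $\mathbb E\,\Gamma^2\le C\sum_S\sum_{S'\sim S}\psi(S')^2\le C$.

By Cauchy–Schwarz, the $\frac12$-Hölder norm of $\langle M\rangle$ is bounded in $L^2$. Martingales with $C$-tight brackets and vanishing jumps are $C$-tight [JS, VI.4.13 and VI.3.26]. By (11) and stationarity, the convergence is uniform on compact sets.

Finally, the Burkholder–Rosenthal inequality gives $\mathbb EM_t^4\le C(\mathbb E\langle M\rangle_t^2+\ell^{-4})\le C$ for $t\le t_0$. The increments (11) thus have bounded fourth moments, which proves (3). ∎

## 4. The Lieb–Liniger gas

We regard $\varphi$ as a function of finite configurations. Let $dS$ be Lebesgue measure on the union of the ordered chambers. Write $\varphi(S,y)$ for the value with a point $y$ added, and $\varphi(S,y,y)$ for the boundary trace with a double point. Put
$$\rho(y)=\int|\varphi(S,y)|^2dS,\qquad e(y)=\int\Big(|\partial_y\varphi(S,y)|^2+\gamma|\varphi(S,y,y)|^2\Big)dS.$$
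The form of $\mathcal H$ is $\int(e+v\rho)$. Its domain consists of functions that are $H^1$ in each chamber, vanish on $\partial\Lambda$, and have finite potential energy. For $\gamma=\infty$ the traces $\varphi(S,y,y)$ must vanish, and the second term of $e$ is omitted.

### 4.1 Local bounds

We first prove a local exclusion bound, in the spirit of [LPS]. Let $0<\gamma'\le\gamma$ be finite, and let $J$ be an interval of length $d\le1/\gamma'$. With $N_J$ the number of particles in $J$,
$$\int_Je\ge\kappa\,\frac{\gamma'}d\,\big\langle\varphi,(N_J-1)_+\varphi\big\rangle.\tag{12}$$

On the unit square, the Poincaré and trace inequalities give $\|\nabla\Psi\|^2+2\int|\Psi(y,y)|^2dy\ge2\kappa\|\Psi\|^2$. By scaling, two particles in $J$ with Neumann conditions have energy at least $2\kappa\gamma'/d$. Now fix which particles lie in $J$, group them into disjoint pairs, and drop all other interactions. Since $2\lfloor k/2\rfloor\ge(k-1)_+$, this proves (12).

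Dividing a unit interval $J$ into $m$ equal parts and taking $\gamma'=1$ gives
$$\int_J\rho\le\frac1{\kappa m}\int_Je+m\|\varphi\|^2.\tag{13}$$

**Lemma 6.** For every $L>0$, $\;\int_{-L}^\infty\big(e+(1+v_+)\rho\big)\le C_L\|\varphi\|_+^2$.

*Proof.* Let $\theta(u)=\frac\pi2\min(1,\exp(u+L))$ and $w=\sin^2\theta$, so that $\theta'^2\le Cw$. View $\varphi$ as a symmetric function of $N$ variables. For $I\subset\{1,\dots,N\}$ put
$$\varphi_I=\varphi\prod_{i\in I}\sin\theta(u_i)\prod_{i\notin I}\cos\theta(u_i).$$
By the IMS formula, the energy of $\varphi$ is the sum of the energies of the $\varphi_I$, minus $\int\theta'^2\rho$.

The terms involving only variables outside $I$ contribute at least $E\|\varphi_I\|^2$. Summed over $I$, the remaining terms are as follows.

* The kinetic energy is $\sum_i\|\partial_i(\varphi\sin\theta(u_i))\|^2\ge\frac12\sum_i\|w(u_i)^{1/2}\partial_i\varphi\|^2-\int\theta'^2\rho$.
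* The potential energy is $\int wv\rho$.
* The interaction carries the weight $1-\cos^4\theta\ge w$.

Hence $q(\varphi,\varphi)\ge\int w\big(\frac12e+(v-C)\rho\big)$.

By (V2), $v-C\ge1+\frac12v_+$ to the right of some fixed point. Divide the remaining half-line into unit intervals $J$. By (V3), $v-C\ge1+\frac12v_+-A_J$ on $J$, where $A_J\ge1$ grows polynomially with the distance from the origin.

The weight $w$ varies by a bounded factor on each $J$. So (13), with $m=\lceil CA_J\rceil$, gives
$$A_J\int_Jw\rho\le\tfrac14\int_Jwe+CA_J^2\,\big(\sup_Jw\big)\|\varphi\|^2.$$
The last terms are summable because $w$ decays exponentially. Since $w=1$ on $[-L,\infty)$, the lemma follows. ∎

### 4.2 Proof of Theorem 2

Let $\sigma(x,S)=(-1)^{\#\{y\in S:\,y>x\}}$. The fermion operators are
$$(a(f)\xi)(S)=\int\sigma(x,S)\bar f(x)\,\xi(S,x)\,dx,\qquad(a^*(f)\varphi)(S)=\sum_{x\in S}\sigma(x,S)f(x)\,\varphi(S\setminus x).$$

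**Condition (C2).** The expectation of $N_J-a^*(e_J)a(e_J)$ equals
$$\int dS\,\min_{b\in\mathbb C}\int_J|\sigma(x,S)\varphi(S,x)-b|^2dx.$$
If $S\cap J=\emptyset$, the sign is constant on $J$ and we use the Poincaré inequality. Otherwise we take $b=0$. This second part is the expectation of $N_J1_{\{N_J\ge2\}}\le2(N_J-1)_+$.

By (12), the total is at most $Cr^{-1}\int_Je$. Particles beyond $s+r$ are controlled by $\int v_+\rho$ and (V2). Lemma 6 now gives (C2).

**Condition (C1).** By linearity we may take $f$ real. We compute for functions that are smooth up to the chamber boundaries, and extend by the trace theorem. The sign $\sigma(x,S)$ jumps by $2\sigma(y,S)$ as $x$ increases through $y\in S$. Hence
$$\partial_y(a(f)\xi)(S)=\int\sigma(x,S)f(x)\,\partial_y\xi(S,x)\,dx-2\sigma(y,S)f(y)\,\xi(S,y),\qquad y\in S,\tag{14}$$
$$\int\sigma(x,S)f'(x)\,\partial_x\xi(S,x)\,dx=-\int\sigma(x,S)f''(x)\,\xi(S,x)\,dx-2\sum_{y\in S}\sigma(y,S)f'(y)\,\xi(S,y).\tag{15}$$
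In both formulas $\xi(S,y)$ has a double point at $y$.

The trace map $\varphi\mapsto\varphi(\cdot,y,y)$ commutes with $a(f)$ and with $a^*(f)$. Indeed, a double point changes no signs, and the two terms of $a^*(f)$ with $x=y$ cancel. Together with (14), this shows that $a^\sharp(f)$ preserves $\mathcal D$, also when $\gamma=\infty$.

It also shows that the interaction terms cancel exactly in $q(a^*(f)\varphi,\xi)-q(\varphi,a(f)\xi)$. The potential terms leave $\langle a^*(vf)\varphi,\xi\rangle$. The kinetic part of $q(a^*(f)\varphi,\xi)$ is
$$\iint\sigma(x,S)\Big[f'(x)\bar\varphi(S)\,\partial_x\xi(S,x)+f(x)\sum_{y\in S}\partial_y\bar\varphi(S)\,\partial_y\xi(S,x)\Big]dx\,dS.$$
Using (14) and (15), we obtain the exact identity
$$\begin{aligned}&q(a^*(f)\varphi,\xi)-q(\varphi,a(f)\xi)-\langle a^*(-f''+vf)\varphi,\xi\rangle\\&\qquad=2\iint\sigma(y,S)\big[f(y)\,\partial_y\bar\varphi(S,y)-f'(y)\,\bar\varphi(S,y)\big]\,\xi(S,y,y)\,dy\,dS.\end{aligned}$$
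By Cauchy–Schwarz and Lemma 6, the right side has modulus at most $C_f\gamma^{-1/2}\|\varphi\|_+\|\xi\|_+$. With (V1), this proves (C1). Proposition 4 applies. ∎

## 5. Fixed particle number

To apply Theorem 2 at fixed $N$, we need every $N$ to be optimal for some chemical potential.

**Lemma 7.** For each $c>0$, the sequence $(E_N)_{N\ge0}$, with $E_0=0$, is convex.

The proof uses preservation of stable polynomials by semigroups, an idea from [BBL, LV]; see also [X3]. A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. We use two known results.

* (Laguerre.) For $0<\zeta<1$, all roots of $\sum_k\binom nk\zeta^{k(k-1)}s^k$ are negative reals.
* ([BB, Theorem 1.1].) Let $\mathcal T$ be a linear operator on polynomials of degree at most $n$ in each variable. If $\mathcal T\big[\prod_x(z_x+w_x)^n\big]$ is stable in $(z,w)$, then $\mathcal T$ maps stable polynomials to stable polynomials or to zero.

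For the map $z_x^k\mapsto\zeta^{k(k-1)}z_x^k$, Laguerre's result factors this test polynomial into linear forms with positive coefficients. So this map preserves stability.

*Proof.* On $\Lambda_\epsilon=\epsilon\mathbb Z\cap[-1/\epsilon,1/\epsilon]$, let $k$ be the discrete Dirichlet version of $-\partial^2+x^2$. Put
$$H_N^\epsilon=\sum_ik_i+\frac{2c}\epsilon\sum_{i<j}1_{\{x_i=x_j\}},$$
and let $E_N^\epsilon$ be its lowest eigenvalue. Encode a symmetric function $\Psi$ on $\Lambda_\epsilon^N$ by the polynomial $\sum\Psi(x_1,\dots,x_N)z_{x_1}\cdots z_{x_N}$.

The one-body semigroup acts by the substitution $z\mapsto e^{-tk}z$. This matrix is invertible with nonnegative entries, so the substitution preserves stability. The interaction semigroup acts in each variable by the map above, with $\zeta=e^{-tc/\epsilon}$. By the Trotter formula and Hurwitz's theorem, $\bigoplus_Ne^{-tH_N^\epsilon}$ preserves stability.

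Apply it to $(1+\sum_xz_x)^n$ and set every $z_x=s$. It follows that
$$\sum_{N=0}^n\binom nNZ_N(t)\,s^N,\qquad Z_N(t)=\langle1,e^{-tH_N^\epsilon}1\rangle,$$
has only real roots. Newton's inequalities give $Z_N^2\ge Z_{N-1}Z_{N+1}$ for $0<N<n$. By Perron–Frobenius, $-t^{-1}\log Z_N(t)\to E_N^\epsilon$. Since $n$ is arbitrary, $E_N^\epsilon$ is convex in $N$.

It remains to check that $E_N^\epsilon\to E_N$ for fixed $N$. Sampling smooth compactly supported trial functions gives $\limsup E_N^\epsilon\le E_N$.

Conversely, interpolate the normalized lattice minimizer multilinearly. By Jensen's inequality the kinetic energy does not increase, and the potential energy increases by at most $o(1)$. In each cell, the interpolant differs from a corner value by at most $C\epsilon$ times the largest discrete gradient there. So the norm changes by $O(\epsilon)$, and the $L^2$ norm of each diagonal trace changes by $O(\epsilon^{1/2})$. Thus $E_N\le\liminf E_N^\epsilon$. ∎

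### Proof of Theorem 3

By Lemma 7, $k=N$ minimizes $E_k-\mu k$. The ground state of $H_N$ is therefore a ground state of $\bigoplus_k\ell^2(H_k-\mu k)$. In the variables $u$, this Hamiltonian has the form of Theorem 2 with
$$v(u)=u+\ell^4u^2,\qquad\gamma=c\ell.$$
Put $b=(cN)^{1/3}$. Convexity gives $E_N/N\le\mu\le E_{2N}/N$.

**Upper bound on $\mu$.** A product trial state of width $b$ gives $E_{2N}\le CN(b^{-2}+b^2+cN/b)$. Hence $\mu\le Cb^2$.

**Lower bound on $\mu$.** Suppose $1\le c\le N^{1/4}$. Divide $[-b,b]$ into $m=\lceil N/2\rceil$ intervals of length $d\le4b/N$. For large $N$ we have $d\le1/c$. Use (12), in the original variables, inside $[-b,b]$, and use $x^2\ge b^2$ outside. This gives
$$E_N\ge\min(\kappa c/d,\,b^2)\,(N-m)\ge\kappa'b^2N.$$
So $\mu\ge\kappa'b^2$ in this range. Since $E_N$ increases with $c$, we also have $\mu\to\infty$ for any sequence $c_N\ge1$. Thus $\ell\to0$ and the potentials are admissible.

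These bounds show that $\gamma\ge\kappa(c^8/N)^{1/9}$ for all $c\ge1$, and that $\gamma\le C(c^8/N)^{1/9}$ when $c\le N^{1/4}$.

**Sufficiency.** If $c/N^{1/8}\to\infty$, then $\gamma\to\infty$ and Theorem 2 applies.

**Necessity.** Otherwise $\gamma$ is bounded along a subsequence. Let $B(f)$ be the *bosonic* annihilator, for a real normalized $f\in C_c^\infty$, and let $\rho$ be the density of $\psi$. Since $q(\psi,\cdot)=0$, the canonical commutation relations give the double-commutator identity
$$0\le q\big(B^*(f)\psi,B^*(f)\psi\big)+q\big(B(f)\psi,B(f)\psi\big)=\int(f'^2+vf^2)+4\gamma\int f^2\rho.$$

Take for $f$ a fixed bump function translated into $[-L-1,-L]$. Along the subsequence,
$$\liminf\int_{-L-1}^{-L}\rho\ge\kappa(L-C),$$
with $\kappa$ and $C$ independent of $L$. The Airy point process has mean density asymptotic to $\sqrt L/\pi$ near $-L$. For large $L$ this contradicts the convergence of mean counts required of an Airy edge. ∎
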